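\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the gravitational center of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Can the gravitational field of a homogeneous convex body vanish at more than one
point? This question belongs to the theory of radial centers, which goes back to
Moszy\'nska \cite{Mo}; see \cite{HMP} for its physical meaning. A center of order
$\alpha$ of a convex body $K\subset\R^n$ is a point of global extremum of the
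Riesz potential $\int_K|x-y|^{\alpha-n}dy$. Newton's law corresponds to
$\alpha=2$. The center is unique for $\alpha\le 1$ and for $\alpha\ge n+1$, since
the potential is then concave or convex in $K$ \cite{Mo,O1}, and it is
conjectured to be unique for all $\alpha$, see \cite{O2}. In the intermediate range
the concavity argument fails. A proof of uniqueness of the gravitational center was
proposed by Herburt \cite{He}, but it contains an error, see \cite{Sa}. The positive
results known to us in this range concern special bodies: centrally symmetric
ones, large parallel bodies \cite{O2}, nearly spherical bodies \cite{O3},
non-obtuse triangles and certain bodies of revolution \cite{Sa}. The planar
logarithmic potential is an exception, and we return to it below.

Here we settle the gravitational problem. We prove that the Newtonian potential
of any convex body in $\R^n$, $n\ge3$, has exactly one critical point. This point
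is a nondegenerate maximum, and the potential strictly decreases along every ray
issuing from it. The body need not be homogeneous: it is enough that its density
$f$ be such that $f^{-1/2}$ is convex. This condition holds for all log-concave
densities, and it cannot be weakened. The same result holds for Green potentials
in a convex domain. In particular, the solution of $-\Delta u=f$ with zero
boundary values in a bounded convex domain has a single critical point for all
such $f$. For concave $f$ this follows from Kennington's power concavity theorem
\cite{Ke}; see \cite{BDG} for other results in the plane. We also prove the
conjecture on Riesz potentials for all $\alpha$ in the plane, and for all convex
bodies of revolution. For general convex bodies in dimension $n\ge3$ and
$\alpha\in(1,n+1)\setminus\{2\}$, it remains open.

Our method comes from the work of Entov and Etingof \cite{EE1,EE2} on air bubbles
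in a Hele-Shaw cell. When a bubble contracts, its gravity potential changes inside
it only by a constant, so that the critical points stay where they are. In
\cite{EE2} this is used to deduce that a bubble breaks up from the presence of
several extrema. We argue in the opposite direction: we regard the body as a
bubble, and show that it can be contracted without losing convexity. For a planar
bubble of constant density, preservation of convexity is known from the theory of
conformal maps (see \cite{EE1,GV}), so we claim no novelty for the uniqueness of
the center when $n=\alpha=2$. In general we rely on the fact that the density of
charge on a convex conductor is convex along flat parts of its surface. This
consequence of the theorem of Gabriel and Lewis was used by Henrot and Shahgholian
\cite{HS} in the Bernoulli free boundary problem. We construct the contraction
directly, and need no regularity theory for the flow.

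The text is arranged in the following way. Section 2 fixes the setting and recalls
two theorems on conductors. In Section 3, we find layers of mass which can be
removed from a body while keeping it convex, and in Section 4 we assemble them into
a contraction. Section 5 contains the main result, Theorem \ref{main}. In Section
6, we show that the condition on the density is necessary. In Section 7, we deduce
a Brunn--Minkowski inequality for the maximum of the potential. Riesz potentials
are treated in Section 8, by a separate argument.

\section{The setting and some properties of conductors}

\subsection{The gravity potential}
Throughout the paper, $\Omega$ is either the space $\R^n$ with $n\ge3$, or a
bounded convex open set in $\R^n$ with $n\ge2$. In the first case, vanishing on
$\partial\Omega$ means tending to zero at infinity. Let $G(x,y)>0$ be the Green
function of $-\Delta$ in $\Omega$, and $G\mu(x)=\int G(x,y)d\mu(y)$. For
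$\Omega=\R^n$ we have $G(x,y)=\Gamma_n(x-y)$, where $\Gamma_n(x)=c_n|x|^{2-n}$.
A convex body is a compact convex set with nonempty interior. We write $dS$ for the
area measure on its boundary, and $\nu$ for the outer unit normal.

Let $D\subset\Omega$ be a nonempty convex open set. We call a density
$f:D\to(0,\infty)$ {\it admissible} if it is bounded and integrable, and
$f^{-1/2}$ is convex. Such an $f$ is locally Lipschitz in $D$, and its restriction
to a smaller convex open set is again admissible. We extend $f$ by zero, and define
the mass and the potential of a measurable set $A$ by
$$
m(A)=\int_Af(y)dy,\qquad \Pi_A(x)=\int_AG(x,y)f(y)dy .
$$
With this choice of sign, the center is a maximum of the potential. The function
$\Pi_A$ is of class $C^1$ in $\Omega$, of class $C^2$ in $D\cap\inte A$, and
vanishes on $\partial\Omega$. Since $f$ is bounded, $m(A_j\triangle A)\to0$ implies
that $\Pi_{A_j}\to\Pi_A$ in $C^1_{\rm loc}(\Omega)$.

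\begin{example}
Every integrable log-concave function $f=e^{-\varphi}$ is admissible on the
interior of its support, because $e^{\varphi/2}$ is convex. The density
$(1+|x|^2)^{-1}$ on a bounded convex set is admissible, but in general not
log-concave.
\end{example}

\subsection{Conductors}
Let $U$ be a bounded convex open set, or $U=\R^n$ with $n\ge3$, and let
$K\subset U$ be a convex body. Denote by $\Phi_{K,U}$ the continuous function which
equals $1$ on $K$, is harmonic in $U\setminus K$, and vanishes on $\partial U$. The
{\it equilibrium measure} $\sigma_{K,U}=-\Delta\Phi_{K,U}$ is a nonzero positive
measure in $U$, carried by $\partial K$. For $U=\Omega$ we write simply $\Phi_K$
and $\sigma_K$, so that $G\sigma_K=\Phi_K$.

We need two classical results on the function $\Phi=\Phi_{K,U}$.

\begin{theorem}[Gabriel \cite{Ga}, Lewis \cite{Le}]\label{lewis}
For $0<t<1$ the set $\{\Phi\ge t\}$ is a convex body. On its boundary
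$\nabla\Phi\ne0$, and all the principal curvatures are positive.
\end{theorem}

(The case $U=\R^n$ reduces to the bounded one. Convexity follows by exhausting
$\R^n$ with balls, and then one replaces $U$ by $\{\Phi>t/2\}$.) In particular,
$\Phi_K$ does not increase along rays issuing from points of $K$. Thus, in the
sense of distributions in $\Omega$,
\begin{equation}\label{ray}
(x-z)\cdot\nabla\Phi_K(x)\le0\qquad\text{for every }z\in K.
\end{equation}

The second result is a special case of the theory of positive harmonic functions
which vanish on a Lipschitz boundary. For $y\in\partial K$ and $A>1$, let
$$
T_A(y)=\{x\in U\setminus K:\ \Phi(x)>1/2,\ |x-y|\le A\dist(x,K)\}.
$$

\begin{theorem}[Dahlberg \cite{Da}; see also \cite{JK,Je}]\label{dahl}
We have $\sigma_{K,U}=a\,dS$, where $a\in L^2(\partial K)$, $a\ge0$. For every $A$,
the function $y\mapsto\sup_{T_A(y)}|\nabla\Phi|$ belongs to $L^2(\partial K)$. For
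almost every $y\in\partial K$ and every $A$, the gradient $\nabla\Phi(x)$ tends to
$-a(y)\nu(y)$ as $x\to y$ within $T_A(y)$.
\end{theorem}

\subsection{Contractions}
Let $f$ be admissible on $D$. Let us say that a convex body $L\subset D$ is a
{\it contraction} of $D$ if
\begin{equation}\label{contr}
(x-z)\cdot\nabla(\Pi_D-\Pi_L)(x)\le0\qquad\text{for all }x\in\Omega,\ z\in L.
\end{equation}
By (\ref{contr}), every point of $L$ is a global maximum of $\Pi_D-\Pi_L$. Hence
$\Pi_D$ and $\Pi_L$ differ by a constant on $L$, which is the conservation law of
\cite{EE1,EE2}.

The motivation is the following. In a short time a contracting bubble $K$ loses a
layer of mass proportional to $\sigma_K$. So the total loss of potential is a sum
of functions $\Phi_K$ with $K\supset L$, and each of them satisfies (\ref{ray}). The
next two sections turn this picture into a proof.

\section{Removable layers}

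In this section $f$ is admissible on $D$, and $K\subset D$ is a convex body.

\subsection{Convex cuts}
Let $d_K(y)=\dist(y,\R^n\setminus K)$. This function is concave on $K$. For a
continuous function $\psi\ge0$ on $K$, put
$$
K[\psi]=\{y\in K:\ d_K(y)\ge\psi(y)\}.
$$
If $\psi$ is convex, then $K[\psi]$ is a compact convex set.

\begin{lemma}\label{cut}
For every $g\in C(K)$,
$$
\lim_{\eps\to0+}\frac1\eps\int_{K\setminus K[\eps\psi]}g\,dy=\int_{\partial K}g\psi\,dS .
$$
The convergence is uniform when $\psi\ge0$ ranges over a compact subset of $C(K)$.
\end{lemma}

\begin{proof}
By the coarea formula, the expression under the limit equals
$$
\int_0^{\max\psi}ds\int_{\{d_K=\eps s\}}g\,\chi_{\{\psi>s\}}\,dS .
$$
The surfaces $\{d_K=\eps s\}$ bound convex bodies which increase to $K$. So their
areas do not exceed that of $\partial K$, and their area measures converge weakly
to that of $\partial K$. For all but countably many $s$, the set
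$\{\psi=s\}\cap\partial K$ has area zero, and for these $s$ the inner integral
tends to $\int_{\partial K}g\chi_{\{\psi>s\}}dS$. Dominated convergence gives the
formula.

To prove uniformity, we may assume that $g\ge0$, so that both sides are monotone in
$\psi$. Choose a finite $\delta$-net $\psi_1,\dots,\psi_k$ in the compact set. Every
$\psi$ in this set lies between $(\psi_i-\delta)_+$ and $\psi_i+\delta$ for some
$i$. It remains to apply the formula to these $2k$ functions and let $\delta\to0$.
\end{proof}

Let us call a measure on $\partial K$ {\it removable} if it is a limit, in total
variation, of measures $f\psi\,dS$ with $\psi$ nonnegative, continuous and convex on
$K$. Removable measures form a convex cone.

\subsection{Equilibrium layers}
The next theorem is the only place where the convexity of $f^{-1/2}$ plays an
essential role.

\begin{theorem}\label{remov}
Every equilibrium measure $\sigma_{K,U}$ is removable.
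\end{theorem}

\begin{proof}
Let $\Phi=\Phi_{K,U}$ and $K^\eta=\{\Phi\ge1-\eta\}$, where $0<\eta<1/2$. These
convex bodies contain $K$ in their interiors and decrease to $K$ as $\eta\to0$. The
function $d_\eta=d_{K^\eta}$ is positive and concave on $K$. Set
$$
\psi_\eta=\frac{\eta}{f\,d_\eta}=\eta\,\frac{(f^{-1/2})^2}{d_\eta}.
$$
The function $p^2/q$ of two positive variables is convex, increases in $p$ and
decreases in $q$. Therefore $\psi_\eta$ is convex on $K$. Since
$f\psi_\eta=\eta/d_\eta$, it suffices to show that $\eta/d_\eta\to a$ in
$L^1(\partial K)$, where $a$ is the function from Theorem \ref{dahl}.

First we find an integrable majorant. Choose the origin so that
$B_r\subset K\subset B_R$, where $B_r,B_R$ are balls centered at $0$ and $r<R$. For
$y\in\partial K$ define $t>0$ by $(1+t)y\in\partial K^\eta$. If $\eta$ is small,
then $t\le1$ for all $y$. The body $K^\eta$ contains the convex hull of $B_r$ and
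$(1+t)y$, so $d_\eta(y)\ge rt/(1+t)$. For $0<\tau\le t$ we have
$\dist((1+\tau)y,K)\ge\tau r$, and hence $(1+\tau)y\in T_{R/r}(y)$. Integrating
$\nabla\Phi$ from $y$ to $(1+t)y$, we get
$\eta\le tR\sup_{T_{R/r}(y)}|\nabla\Phi|$. Thus
$$
\frac{\eta}{d_\eta(y)}\le\frac{2R}{r}\sup_{T_{R/r}(y)}|\nabla\Phi| ,
$$
and the right hand side is integrable by Theorem \ref{dahl}.

Now we prove convergence almost everywhere. Let $y\in\partial K$ be a point where
$K$ has a unique outer normal $\nu$, and where the limit $-a\nu$ in Theorem
\ref{dahl} exists. Consider the convex sets $C_\eta=(K^\eta-y)/\eta$, and fix
$\xi\in\R^n$. If $\xi\cdot\nu<0$, then $y+\eta\xi\in K$ for small $\eta$. If
$\xi\cdot\nu>0$, then the ray $y+\tau\xi$ is nontangential, so
$$
\Phi(y+\eta\xi)=1-\eta\,a\,\xi\cdot\nu+o(\eta).
$$
Hence, for small $\eta$, we have $\xi\in C_\eta$ if $\xi\cdot\nu\ne0$ and
$a\,\xi\cdot\nu<1$, and $\xi\notin C_\eta$ if $a\,\xi\cdot\nu>1$. A ball $B_\rho$
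with $a\rho<1$ lies in the convex hull of finitely many points of the first kind.
If $a\rho>1$, then $\rho\nu$ is a point of the second kind. So
$d_\eta(y)/\eta\to1/a$, where $1/0=\infty$. The theorem now follows by dominated
convergence.
\end{proof}

\subsection{A conductor in an external field}
Let $\mathcal H$ be the linear span of the functions $G(\cdot,z)$,
$z\in\Omega\setminus K$.

\begin{theorem}\label{field}
Let $h\in\mathcal H$. For all sufficiently small $\tau>0$ there is a removable
measure $\mu$ such that $G\mu=1+\tau h$ in $\inte K$.
\end{theorem}

\begin{proof}
Write $h=\sum b_jG(\cdot,z_j)$. Let $g_j$ be the Green function of
$\Omega\setminus K$ with pole $z_j$, extended by zero to $K$, and let
$\Psi=\Phi_K-\tau\sum b_jg_j$. Then $\Psi=1$ on $K$, $\Psi$ vanishes on
$\partial\Omega$, and $-\Delta\Psi=\mu-\tau\sum b_j\delta_{z_j}$, where $\mu$ is a
signed measure on $\partial K$. Thus $\Psi=G\mu-\tau h$, and $G\mu=1+\tau h$ in
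$\inte K$.

Fix $t$ with $\max_j\Phi_K(z_j)<t<1$. By Theorem \ref{lewis} and the implicit
function theorem, for small $\tau$ the function $\Psi$ equals $t$ on a closed
hypersurface which is $C^2$-close to $\{\Phi_K=t\}$. This hypersurface has positive
principal curvatures, so it bounds a convex open set $U$. We have $K\subset U$ and
$z_j\notin\overline U$. Therefore $\Psi=t+(1-t)\Phi_{K,U}$ in $U$, and
$\mu=(1-t)\sigma_{K,U}$. By Theorem \ref{remov}, $\mu$ is removable.
\end{proof}

\section{Existence of convex contractions}

\begin{theorem}\label{exist}
Let $f$ be admissible on $D$, and $0<m_0<m(D)$. Then $D$ has a contraction of mass
$m_0$.
\end{theorem}

We first contract a body which lies strictly inside $D$.

\begin{lemma}\label{compact}
Let $K\subset D$ be a convex body with $m(K)>m_0$. There is a convex body
$L\subset K$ of mass $m_0$ such that $(x-z)\cdot\nabla(\Pi_K-\Pi_L)(x)\le0$ for all
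$x\in\Omega$ and $z\in L$.
\end{lemma}

\begin{proof}
For a signed measure $\mu$ on $K$, let $\|\mu\|$ be the supremum of $\int g\,d\mu$
over all $1$-Lipschitz functions $g$ with $|g|\le1$. This norm is at most the total
variation, and weak convergence of positive measures implies convergence in it.
For a convex body $L\subset K$, let $E(L)$ be the cone of finite nonnegative
combinations of the measures $\sigma_M$, where $M$ is a convex body with
$L\subset M\subset K$. Note that $E(L)$ grows when $L$ decreases.

Fix $\delta>0$. Let $\mathcal S$ be the family of convex bodies $L\subset K$ such
that
\begin{equation}\label{approx}
m(L)\ge m_0,\qquad
\inf_{\mu\in E(L)}\|f\chi_{K\setminus L}-\mu\|\le\delta\,m(K\setminus L).
\end{equation}
It contains $K$. Both conditions pass to the intersection of a decreasing sequence,
and this intersection is a body since its mass is positive. Nested convex bodies of
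equal mass coincide, so the intersection of any chain in $\mathcal S$ is the
intersection of a decreasing sequence. By Zorn's lemma, $\mathcal S$ has an element
$L$ which is minimal under inclusion.

We claim that $m(L)=m_0$. Suppose that $m(L)>m_0$. By Theorem \ref{remov}, there is
a continuous convex function $\psi\ge0$ on $L$ such that
$$
\|f\psi\,dS-\sigma_L\|<\delta\int_{\partial L}f\psi\,dS .
$$
By Lemma \ref{cut}, for small $\eps$ the convex body $L'=L[\eps\psi]$ satisfies
$$
m_0<m(L')<m(L),\qquad
\|f\chi_{L\setminus L'}-\eps\sigma_L\|\le\delta\,m(L\setminus L').
$$
Since $E(L)+\eps\sigma_L\subset E(L')$, adding this inequality to (\ref{approx})
shows that $L'\in\mathcal S$. This contradicts minimality.

So for every $\delta$ we have a convex body $L_\delta\subset K$ of mass $m_0$, and a
measure $\mu_\delta\in E(L_\delta)$ with
$\|f\chi_{K\setminus L_\delta}-\mu_\delta\|\le\delta\,m(K)$. By Blaschke's selection
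theorem, along a sequence $\delta\to0$ the bodies $L_\delta$ converge to a convex
body $L$ of mass $m_0$. Then $\|\mu_\delta-f\chi_{K\setminus L}\|\to0$, and hence
$G\mu_\delta\to\Pi_K-\Pi_L$ in the sense of distributions. If $z\in\inte L$, then
$z\in L_\delta$ for small $\delta$, and $(x-z)\cdot\nabla G\mu_\delta\le0$ by
(\ref{ray}). This inequality is preserved in the limit. As $\Pi_K-\Pi_L$ is of
class $C^1$, it holds pointwise, and by continuity it extends to all $z\in L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Exhaust $D$ by convex bodies $K_1\subset K_2\subset\dots$ with $m(K_1)>m_0$, and let
$L_j\subset K_j$ be given by Lemma \ref{compact}. The function
$v_j=\Pi_{K_j}-\Pi_{L_j}$ attains its maximum at every point of $L_j$. On $K_1$ we
have
$$
v_j\ge\Pi_{K_1\setminus L_j}\ge c,\qquad
c:=(m(K_1)-m_0)\inf_{K_1\times K_1}G>0 .
$$
Since $v_j\le\Pi_D$, all the bodies $L_j$ lie in $\{\Pi_D\ge c\}$, which is a
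compact subset of $\Omega$. So a subsequence converges to a convex body
$L\subset\overline D\cap\Omega$ of mass $m_0$. Along it, $v_j\to v=\Pi_D-\Pi_L$ in
$C^1_{\rm loc}(\Omega)$, and (\ref{contr}) follows.

It remains to check that $L\subset D$. Let $z\in L\cap\partial D$, and let $H$ be an
open half-space, disjoint from $D$, with $z\in\partial H$. The positive function $v$
is harmonic in $\Omega\cap H$. It is not constant there, because it vanishes on
$\partial\Omega$. It attains its maximum at $z$, so $\nabla v(z)\ne0$ by Hopf's
lemma. But $z$ is an interior maximum point of the function $v\in C^1(\Omega)$,
which is a contradiction.
\end{proof}

\section{Uniqueness of the point of equilibrium}

\subsection{The set of critical points}

\begin{theorem}\label{crit}
Let $f$ be admissible on $D$. The set $Z$ of critical points of $\Pi_D$ in $\Omega$
is a nonempty compact convex subset of $D$, and all its points are global maxima.
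Moreover,
\begin{equation}\label{strict}
(x-z)\cdot\nabla\Pi_D(x)<0\qquad\text{for }z\in Z,\ x\in\Omega\setminus Z,
\end{equation}
and $Z$ lies in the interior of some contraction of $D$.
\end{theorem}

\begin{proof}
Put $L_0=D$. Using Theorem \ref{exist}, let $L_{k+1}$ be a contraction of
$\inte L_k$ of mass $m(L_k)/2$. The set $Z'=\bigcap L_k$ is nonempty, compact and
convex, and $Z'\subset L_2\subset\inte L_1$. Let $z\in Z'$. Adding the inequalities
(\ref{contr}), we get $(x-z)\cdot\nabla(\Pi_{L_k}-\Pi_{L_l})(x)\le0$ for $l>k$.
Since $m(L_l)\to0$, it follows that
$$
w_k(x):=(x-z)\cdot\nabla\Pi_{L_k}(x)\le0,\qquad w_0\le w_k\quad\text{in }\Omega .
$$
In particular $w_0\le0$, so $z$ is a global maximum of $\Pi_D$.

For $k\ge1$ the function $w_k$ is harmonic in the connected set
$\Omega\setminus L_k$. It does not vanish identically there. Otherwise the positive
function $\Pi_{L_k}$ would be constant on the part of each ray from $z$ which lies
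outside $L_k$, and could not vanish on $\partial\Omega$. By the strong maximum
principle, $w_k<0$ in $\Omega\setminus L_k$. Therefore $w_0<0$ in
$\Omega\setminus Z'$. This shows that $Z=Z'$, and proves (\ref{strict}).
\end{proof}

\subsection{Nondegeneracy}
We can now prove the main result. The idea is that a degenerate maximum could be
turned into a saddle by a convex cut.

\begin{theorem}\label{main}
Let $\Omega$ be $\R^n$ with $n\ge3$, or a bounded convex open set in $\R^n$ with
$n\ge2$. Let $D\subset\Omega$ be a nonempty convex open set, and $f>0$ a bounded
integrable function on $D$ such that $f^{-1/2}$ is convex. Then

(i) the potential $\Pi_D$ has exactly one critical point $x_*$ in $\Omega$;

(ii) this point lies in $D$, and the Hessian of $\Pi_D$ at $x_*$ is negative
definite;

(iii) $(x-x_*)\cdot\nabla\Pi_D(x)<0$ for all $x\in\Omega\setminus\{x_*\}$.
\end{theorem}

\begin{proof}
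It is enough to show that the Hessian is negative definite at every point
$x_0\in Z$. Indeed, the convex set $Z$ is then discrete, so it is a single point,
and everything follows from Theorem \ref{crit}.

Let $K$ be a contraction of $D$ with $x_0\in\inte K$. As $\Pi_D-\Pi_K$ is constant
on $K$, we may work with $\Pi_K$. Its gradient vanishes at $x_0$, and its Hessian
there is negative semidefinite. Suppose that $\partial_e^2\Pi_K(x_0)=0$ for some
unit vector $e$.

The linear map
$$
\mathcal H\to\R^n\times\R,\qquad h\mapsto(\nabla h(x_0),\,\partial_e^2h(x_0))
$$
is surjective. To see this, suppose that
$b\cdot\nabla_xG(x_0,z)+b_0\,\partial_e^2G(x_0,z)=0$ for all
$z\in\Omega\setminus K$, the derivatives being taken in the first variable. By
analyticity this holds for all $z\in\Omega\setminus\{x_0\}$. The singularity of
order $|z-x_0|^{-n}$ gives $b_0=0$, and then the one of order $|z-x_0|^{1-n}$ gives
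$b=0$.

So we can choose $h_0,\dots,h_n\in\mathcal H$ such that
$\partial_e^2h_i(x_0)<0$, and the vectors $\nabla h_i(x_0)$ are the vertices of a
simplex with $0$ in its interior. By Theorem \ref{field}, for small $\tau>0$ the
functions $1+\tau h_i$ coincide in $\inte K$ with potentials of removable measures.
Both conditions are stable under small perturbations. Hence there are continuous
convex functions $\psi_0,\dots,\psi_n\ge0$ on $K$ such that the potentials
$P_i=G(f\psi_i\,dS)$ have the same two properties as the $h_i$.

For $\lambda$ in the simplex $\Sigma=\{\lambda_i\ge0,\ \sum\lambda_i=1\}$, put
$$
K_{\eps,\lambda}=K\Big[\eps\sum\lambda_i\psi_i\Big],\qquad
P_{\eps,\lambda}=\frac1\eps\big(\Pi_K-\Pi_{K_{\eps,\lambda}}\big).
$$
For small $\eps$, the concave function $d_K-\eps\sum\lambda_i\psi_i$ is positive in
a fixed neighborhood of $x_0$. So $K_{\eps,\lambda}$ is a convex body containing
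this neighborhood, and the zero set of this function has measure zero. It follows
that the map $F_\eps(\lambda)=\nabla P_{\eps,\lambda}(x_0)$ is continuous on
$\Sigma$. The derivatives of $G(x,y)$ at $x=x_0$ are continuous in $y\ne x_0$, so by
Lemma \ref{cut},
$$
F_\eps(\lambda)\to\sum\lambda_i\nabla P_i(x_0),\qquad
\partial_e^2P_{\eps,\lambda}(x_0)\to\sum\lambda_i\partial_e^2P_i(x_0)<0
$$
as $\eps\to0$, uniformly in $\lambda$. The limit of $F_\eps$ is an affine bijection
of $\Sigma$ onto a simplex with $0$ in its interior. By Brouwer's degree theory, for
small $\eps$ there is $\lambda$ with $F_\eps(\lambda)=0$. The convex body
$K'=K_{\eps,\lambda}$ then satisfies
$$
\nabla\Pi_{K'}(x_0)=0,\qquad
\partial_e^2\Pi_{K'}(x_0)=-\eps\,\partial_e^2P_{\eps,\lambda}(x_0)>0 .
$$
Thus $x_0$ is a critical point of $\Pi_{K'}$ which is not a maximum. This
contradicts Theorem \ref{crit}, applied to $\inte K'$.
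\end{proof}

Taking $\Omega=\R^n$, and then $\Omega=D$, we obtain two corollaries.

\begin{corollary}\label{grav}
The gravitational field of a homogeneous convex body in $\R^n$, $n\ge3$, vanishes at
exactly one point. The same is true for any mass distribution with a nonzero
integrable log-concave density.
\end{corollary}

\begin{corollary}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex open set, and $f>0$ a bounded
function on $\Omega$ such that $f^{-1/2}$ is convex. Then the solution of the problem
$-\Delta u=f$, $u|_{\partial\Omega}=0$, has exactly one critical point in $\Omega$.
This point is nondegenerate, and the sets $\{u>t\}$ are star-shaped with respect
to it.
\end{corollary}

\section{Necessity of the condition on the density}

In this section and the next one, $\Omega$ is the whole space. We will use the
following observation.

\begin{remark}\label{two}
Suppose that a potential takes, at two points on opposite sides of a hyperplane,
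values greater than its supremum over this hyperplane. Then it attains a maximum in
each of the two open half-spaces, so it has at least two critical points.
\end{remark}

\begin{theorem}
Let $f$ be a positive continuous function on a convex open set $D\subset\R^n$,
$n\ge3$. The potential $\Pi_K$ has only one critical point for every convex body
$K\subset D$ if and only if $f^{-1/2}$ is convex.
\end{theorem}

\begin{proof}
Sufficiency is contained in Theorem \ref{main}. Assume that $f^{-1/2}$ is not
convex. Then we can choose coordinates $(t,y')\in\R\times\R^{n-1}$, numbers
$t_1<t_2<t_3$ with $(t_i,0)\in D$, and an affine function $\ell$, positive on
$[t_1,t_3]$, such that $q(t)=f(t,0)\ell(t)^2$ satisfies
$$
q(t_1)=q(t_3)=1,\qquad q(t_2)<1 .
$$
Let $I$ be a closed interval with $[t_1,t_3]$ in its interior, such that $\ell>0$ on
$I$ and $I\times\{0\}\subset D$. For small $\eps$ the truncated cone
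$K_\eps=\{t\in I,\ |y'|\le\eps\ell(t)\}$ lies in $D$.

Let $A(\rho,\delta)$ be the integral of $\Gamma_n$ over the cylinder
$\{|t|<\delta,\ |y'|<\rho\}$. Then $A(\rho,\delta)=\rho^2A(1,\delta/\rho)$. As
$T\to\infty$, the quantity $A(1,T)$ has a finite positive limit if $n\ge4$, and is
asymptotic to a positive multiple of $\log T$ if $n=3$. Put
$\kappa(\eps)=A(\eps,1)$. In both cases $\eps^{n-1}=o(\kappa(\eps))$, and
$A(b\eps,\delta)/\kappa(\eps)\to b^2$ for fixed $b,\delta>0$.

Let $s$ be an interior point of $I$. The part of $K_\eps$ where $|t-s|\ge\delta$
contributes $O(\eps^{n-1})$ to $\Pi_{K_\eps}(s,0)$. The remaining part lies between
two cylinders of radii $\eps(\ell(s)\pm O(\delta))$. Letting $\eps\to0$ and then
$\delta\to0$, we get
$$
\Pi_{K_\eps}(s,0)/\kappa(\eps)\to q(s).
$$
Further, $f(t,y')=(1+o(1))f(t,0)$ uniformly on $K_\eps$, and the integral
$\int_{|y'|<\rho}\Gamma_n(t-s,x'-y')dy'$ is largest at $x'=0$. So
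$\sup_{x'}\Pi_{K_\eps}(s,x')/\kappa(\eps)$ also tends to $q(s)$. For small $\eps$,
Remark \ref{two} applies to the hyperplane $t=t_2$, and $\Pi_{K_\eps}$ has at least
two critical points.
\end{proof}

\section{A Brunn--Minkowski inequality for the maximum of the potential}

Let $f=1$, and let $T(K)=\max\Pi_K$ be the value of the potential at the
gravitational center of a convex body $K$.

\begin{theorem}\label{bm}
For any convex bodies $K_0,K_1\subset\R^n$, $n\ge3$,
$$
T(K_0+K_1)^{1/2}\ge T(K_0)^{1/2}+T(K_1)^{1/2}.
$$
\end{theorem}

\begin{proof}
Put $K_s=(1-s)K_0+sK_1$. For $R>0$, let $W_R$ be the Newtonian potential of the
convex body
$$
\{(y,t):\ 0\le t\le R,\ y\in K_{t/R}\}\subset\R^{n+1}.
$$
Fix $s\in(0,1)$. Since $\int_\R\Gamma_{n+1}(y,t)dt=\Gamma_n(y)$, we have
$$
|W_R(x,Rs)-\Pi_{K_s}(x)|\le
\int_\R\int_{K_{s+t/R}\triangle K_s}\Gamma_{n+1}(x-y,t)\,dy\,dt,
$$
where $K_r=\emptyset$ for $r\notin[0,1]$. The region $|t|>t_0$ contributes
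$O(t_0^{2-n})$, uniformly in $x$ and $R$. The rest of the domain of integration has
measure tending to zero as $R\to\infty$. Hence $W_R(x,Rs)\to\Pi_{K_s}(x)$ uniformly
in $x$.

Let $0<s_1<s_2<s_3<1$. If $T(K_{s_2})$ were smaller than both $T(K_{s_1})$ and
$T(K_{s_3})$, then by Remark \ref{two} the potential $W_R$ would have two critical
points for large $R$. Corollary \ref{grav} excludes this. As $T$ is continuous, we
conclude that $T(K_s)\ge\min(T(K_0),T(K_1))$ for all $s\in[0,1]$. Finally, $T$ is
homogeneous of degree $2$. The theorem follows by applying the last inequality to
the bodies $K_i/a_i$, where $a_i=T(K_i)^{1/2}$, with $s=a_1/(a_0+a_1)$.
\end{proof}

\begin{remark}
If $K=-K$, then $T(K)=\Pi_K(0)$ is a constant multiple of the dual quermassintegral
of order $2$. For such bodies Theorem \ref{bm} is a case of Lutwak's conjecture,
which was proved by Sadovsky and Zhang \cite{SZ} for all orders in $(0,n]$. Thus, for
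order $2$, the symmetry assumption can be dropped, provided that each of the three
bodies is measured from its own gravitational center.
\end{remark}

\section{Riesz potentials}

\subsection{The gradient and the Hessian}
Let $K\subset\R^n$, $n\ge2$, be a convex body, and let $\alpha>1$. Put
$$
V(x)=\int_Kk(|x-y|)dy,
$$
where $k(r)=r^{\alpha-n}/(n-\alpha)$ if $\alpha\ne n$, and $k(r)=-\log r$ if
$\alpha=n$. The centers of order $\alpha$ are the maximum points of $V$. The
function $V$ is of class $C^1$ in $\R^n$ and smooth in $\inte K$, and
\begin{equation}\label{grad}
\nabla V(x)=\int_K(y-x)|y-x|^{\alpha-n-2}dy .
\end{equation}
If $x\notin\inte K$, then $K$ lies on one side of a hyperplane through $x$, so
$\nabla V(x)\ne0$. If $x\in\inte K$, then in polar coordinates
$$
\nabla V(x)=\frac1{\alpha-1}\int_{S^{n-1}}\rho_x(\theta)^{\alpha-1}\theta\,d\theta,
$$
where $\rho_x(\theta)$ is the distance from $x$ to $\partial K$ in the direction
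$\theta$.

Let us place the origin at a critical point of $V$. Let $K^\circ$ be the polar body.
Its support function is the gauge $\|\cdot\|_K$ of $K$. For almost every $\theta$
the gauge is differentiable at $\theta$, and its gradient $N(\theta)$ is the unique
point of $K^\circ$ at which $\xi\cdot\theta$ is maximal. No affine hyperplane
contains almost all the values of $N$. Indeed, its intersection with $K^\circ$ would
otherwise have the same support function as $K^\circ$.

The functions $x\mapsto\rho_x(\theta)$ are uniformly Lipschitz near $0$, and satisfy
$\|x+\rho_x(\theta)\theta\|_K=1$. Since $N(\theta)\cdot\theta=1/\rho_0(\theta)$,
their gradient at $x=0$ equals $-\rho_0(\theta)N(\theta)$ for almost every $\theta$.
So, in terms of the measure $d\omega=\rho_0^{\alpha-1}d\theta$, we obtain
\begin{equation}\label{hess}
\int\theta\,d\omega=0,\qquad M:=-D^2V(0)=\int\theta\otimes N(\theta)\,d\omega .
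\end{equation}
The matrix $M$ is symmetric, and its trace $\int\rho_0^{-1}d\omega$ is positive.

\subsection{Planar bodies and bodies of revolution}

\begin{theorem}\label{riesz}
Let $\alpha>1$. Assume that either (i) $n=2$, or (ii) $n\ge3$ and $K$ is a convex
body of revolution. Then $V$ has exactly one critical point, and it is a
nondegenerate maximum.
\end{theorem}

\begin{proof}
By (\ref{grad}), the field $-\nabla V$ points outwards on a large sphere, so its
degree in a large ball is $1$. It therefore suffices to show that $M$ is positive
definite at every critical point. Indeed, all the zeros of the field are then
isolated and have index $1$.

(i) Regard $(1,\theta)$ and $(1,N)$ as vectors in $\R^3$. By (\ref{hess}), the matrix
$\int(1,\theta)\otimes(1,N)\,d\omega$ is block triangular, with determinant
$\omega(S^1)\det M$. By the integral form of the Cauchy--Binet formula,
$$
\omega(S^1)\det M=\frac16\iiint[\theta_1,\theta_2,\theta_3]\,[N_1,N_2,N_3]\,
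d\omega(\theta_1)d\omega(\theta_2)d\omega(\theta_3).
$$
Here $N_i=N(\theta_i)$, and $[p_1,p_2,p_3]$ is the determinant with rows $(1,p_i)$,
that is, twice the oriented area of the triangle $p_1p_2p_3$.

Suppose that both triangles are nondegenerate. The function
$\xi\mapsto\xi\cdot\theta_i$ attains its maximum over the triangle $N_1N_2N_3$ at
$N_i$, so $\theta_i$ lies in the normal cone at this vertex. The normal cones go
around the circle in the same cyclic order as the vertices. Hence the two triangles
have the same orientation, and the integrand is positive.

The first triangle is nondegenerate for almost all triples. The second one is
nondegenerate on a set of positive measure. Indeed, by the same formula,
$\frac16\iiint[N_1,N_2,N_3]^2$ is the Gram determinant of the constant $1$ and the
two coordinates of $N$, and these functions are linearly independent. So
$\det M>0$. As the trace is positive, $M$ is positive definite.

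(ii) Let the axis of revolution be the first coordinate axis, and let $j\ge2$. The
chords of $K$ parallel to the $j$-th axis have the form $|y_j|\le b$. A chord whose
line is at distance $r$ from $x$ contributes to $\partial_jV(x)$ the amount
$$
k\big(\sqrt{r^2+(x_j+b)^2}\big)-k\big(\sqrt{r^2+(x_j-b)^2}\big),
$$
which has the sign of $-x_j$. Thus all critical points lie on the axis, and by
symmetry the matrix $M$ at such a point is diagonal.

Now let subscripts denote coordinates. The body $K^\circ$ is also a body of
revolution, and $N$ maximizes $\xi\cdot\theta$ on it. Comparing $N$ with its mirror
image, we get $\theta_jN_j\ge0$ for $j\ge2$. The function $N_j$ does not vanish
almost everywhere, so $M_{jj}>0$. Next, $N_1$ depends only on $\theta_1$. It is a
nondecreasing function of $\theta_1$, since the support point moves monotonically
along a meridian of $K^\circ$, and it is not constant. Choose $c$ such that
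$N_1\le c$ for $\theta_1<0$, and $N_1\ge c$ for $\theta_1>0$. By (\ref{hess}),
$$
M_{11}=\int\theta_1(N_1-c)\,d\omega>0 .\qedhere
$$
\end{proof}

\begin{remark}
Together with the results of \cite{Mo,O1} for $\alpha\le1$, part (i) proves that a
planar convex body has a unique center of every order. Part (ii) answers, for Riesz
kernels, the question on axially symmetric convex bodies asked by Sakata \cite{Sa}.
\end{remark}

\end{document}
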